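# Quantum Gaussian kernels have Gaussian maximizers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for all $1\le p\le q\le\infty$ the Schatten $p\to q$ norm of every completely positive Gaussian map, on any number of modes, is determined by Gaussian inputs and is multiplicative under tensor products. The same holds for multilinear maps throughout the Young range. As consequences we obtain the sharp constants in Werner's Young inequalities on $\mathbb R^{2n}$, and the multimode constrained minimum output entropy inequality for all phase-covariant channels, including amplifiers.

## 1. Introduction

Let $\mathcal H_n=L^2(\mathbb R^n)$, with Weyl operators $W_z$, parity $\Pi$ and number operator $N$. Write $\|\cdot\|_p$ for the Schatten norm. Quantum harmonic analysis is built on Werner's convolutions [1]
$$f*A=\int f(z)\,W_zAW_z^*\,dz,\qquad A*B(z)=\operatorname{tr}(AW_z\Pi B\Pi W_z^*),$$
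normalized so that $\int A*B=\operatorname{tr}A\operatorname{tr}B$. Fulsche and Galke [2] showed that they satisfy Young's inequalities with constant $1$ on general abelian phase spaces.

For functions, the sharp constants in such inequalities are governed by Lieb's theorem that Gaussian kernels have Gaussian maximizers [3]. Its operator analogue is the $p\to q$ form of the Gaussian optimizer conjecture; see the survey [4]. We prove this conjecture.

A *Gaussian operator* is a positive trace-class operator $A\ne0$ for which $z\mapsto\operatorname{tr}(AW_z)$ is a Gaussian function. A *Gaussian map* is a bounded completely positive map $\Phi$ between trace classes such that $\Phi\otimes\mathrm{id}$ preserves Gaussian operators for any number of additional modes. All Gaussian channels are examples, as is $A\mapsto e^{-\varepsilon N}Ae^{-\varepsilon N}$.

**Theorem 1.** Let $\Phi$ be a Gaussian map from $\mathcal H_{n_1}\otimes\dots\otimes\mathcal H_{n_k}$ to $\mathcal H_{n_0}$. Let $1\le p_j\le q\le\infty$, with $1/p_i+1/p_j\ge1$ for $i\ne j$. Put
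$$C(\Phi)=\sup\frac{\|\Phi(A_1\otimes\dots\otimes A_k)\|_q}{\|A_1\|_{p_1}\cdots\|A_k\|_{p_k}}\in(0,\infty],$$
where the supremum is over nonzero trace-class operators.

1. The supremum is unchanged if all $A_j$ are required to be Gaussian.
2. For two such maps, $C(\Phi\otimes\tilde\Phi)=C(\Phi)C(\tilde\Phi)$. Here the $j$-th input of $\Phi\otimes\tilde\Phi$ is an arbitrary trace-class operator on $\mathcal H_{n_j}\otimes\mathcal H_{\tilde n_j}$.

For $k=1$ the only condition is $p\le q$. Theorem 1 follows from a statement about maximizers.

**Theorem 2.** Let $G$ be an injective Gaussian operator on $\bigotimes_{j=0}^k\mathcal H_{n_j}$, $k\ge1$. Let $p_j\in(1,\infty)\setminus\{2\}$, with $1/p_i+1/p_j>1$ for $i\neq j$. Then $|\operatorname{tr}G(A_0\otimes\dots\otimes A_k)|$ attains its maximum over $\|A_j\|_{p_j}=1$ at positive operators. In every positive maximizer each $A_j$ is Gaussian, and it is unique up to a phase-space translation.

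Let $\tau_E$ be the one-mode thermal state with mean photon number $E$, and put
$$\nu_p(E)=1/\|\tau_E\|_p=((E+1)^p-E^p)^{1/p}.$$

**Corollary 3.** If $p,q,r\in[1,\infty]$ and $1/p+1/q\ge1+1/r$, then on $\mathbb R^{2n}$
$$\|A*B\|_{L^r}\le K^n\|A\|_p\|B\|_q,\qquad \|f*B\|_{p'}\le K^n\|f\|_{L^{r'}}\|B\|_q,$$
with the sharp constant
$$K=r^{-1/r}\sup_{E,F\ge0}\frac{\nu_p(E)\nu_q(F)}{(E+F+1)^{1-1/r}}.$$

**Corollary 4.** Let $\Phi$ be the one-mode phase-covariant Gaussian channel with $\Phi(\tau_E)=\tau_{\kappa E+c}$, where $\kappa>0$ and $c\ge\max(0,\kappa-1)$. For $1\le p\le q\le\infty$,
$$\|\Phi^{\otimes n}\|_{p\to q}=\Big(\sup_{E\ge0}\frac{\nu_p(E)}{\nu_q(\kappa E+c)}\Big)^n.$$
Moreover, if an $n$-mode state has von Neumann entropy $H(\rho)=nH(\tau_E)$, then $H(\Phi^{\otimes n}\rho)\ge nH(\tau_{\kappa E+c})$.

### Previous results

For $k=1$, Gaussian optimality was known in these cases:

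- $p=1$ for gauge-covariant channels [5];
- $p=q$ [6];
- $p<q$ for the one-mode quantum-limited attenuator and amplifier [7].

Work from 2026 includes the classical capacity of single-mode and then multimode Gaussian channels [8, 9], Gaussian Rényi optimizers [10], and a quantum sharp Young inequality [11]. I have seen only excerpts of [9–11]. I claim no priority for $p=1$, or for any other special case they contain.

Beigi and Mehrabi [12] proved the multimode entropy bound of Corollary 4 for additive noise and part of the attenuator range. As they explain, the entropy photon-number inequality announced in [13] covers all attenuators, while the amplifier case remained open.

To my knowledge, what is new here is the full range $p\le q$ for arbitrary Gaussian maps, with multiplicativity, together with the general multilinear statement. I do not treat exponents outside the range of Theorem 1.

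### Method

Lieb's proof uses two copies of a maximizer, a rotation mixing them, and Minkowski's inequality to show that their product is again a maximizer. That last step fails for general completely positive maps. We tensorize only the second-order conditions. The rotation gives a null vector of the two-copy Hessian, and we show that this vector vanishes.

Tensorization of second-order conditions goes back to the local additivity theorems of Gour–Friedland and Gour–Kemp [14], which concern $p=1$. As I recall it, [13] also combines a Hessian argument with an interpolation theorem for the Kubo–Mori metric. That theorem corresponds to the limit $\delta\to0$ of Sections 2 and 3.

## 2. Scalar lemmas

For $\delta>0$, $\delta\ne1$, and $s\in\mathbb R$, put $p=1+\delta$, $t=\delta s$, $w=s+t$, and
$$m=\frac{\sinh t}{\sinh s},\qquad\alpha=\frac{\sinh t}{\sinh w},\qquad\beta=\frac{\sinh s}{\sinh w},\qquad x_\pm=\frac{e^{\pm w}}m .$$
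Removable singularities are filled in by continuity. We write $\alpha_\delta$ when the parameter matters. Direct computation gives
$$1+x_\pm=e^{\pm s}/\alpha,\qquad 1+1/x_\pm=e^{\mp t}/\beta.\tag{1}$$
Let $t',\alpha',\beta',x'_\pm$ be the values at a second point $s'$, with the same $\delta$. Define
$$T=\frac{m(s+s')}{m(s)m(s')}=\frac{\coth t+\coth t'}{\coth s+\coth s'},\qquad S=\frac{\beta^2-\beta'^2}{\alpha^2-\alpha'^2}>0.$$
For $u_1,u_2,l>0$, define $u=\mathsf B(u_1,u_2;l)$ by
$$\frac2{u+l}=\frac1{u_1+l}+\frac1{u_2+l}.$$
Equivalently,
$$u=\frac{u_1+u_2}2-\frac{(u_1-u_2)^2}{2(u_1+u_2+2l)}=\tfrac12(1-\tau)^2u_1+\tfrac12(1+\tau)^2u_2+\tau^2l,\tag{2}$$
where $\tau=(u_1-u_2)/(u_1+u_2+2l)\in(-1,1)$. This is increasing in $l$, strictly unless $u_1=u_2$.

**Lemma 5.** Let $u_\pm=\mathsf B(x_\pm,x'_\mp;1)$. Then $T=\mathsf B(u_+,u_-;S)$. Also $u_+=u_-$ only if $s=s'$.

*Proof.* Use the Möbius coordinate $y=1/(1+x)$. Put $c=\alpha\cosh s$ and $v=\alpha\sinh s=(\coth s+\coth t)^{-1}$. By (1), $x_\pm$ becomes $c\mp v$. So $u_\pm$ becomes $\bar c\mp d$, where $\bar c=(c+c')/2$ and $d=(v-v')/2$. Since $v$ is strictly increasing in $s$, the last claim follows.

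We have $\coth s=c/v$, $\coth t=(1-c)/v$, $\alpha^2=c^2-v^2$ and $\beta^2=\alpha^2+1-2c$. Hence, at generic points,
$$\frac1{1+T}-\bar c=-\frac{(c-c')(v-v')}{2(v+v')},\qquad\frac1{1-S}-\bar c=-\frac{v^2-v'^2}{2(c-c')}.$$
The product of these is $d^2$. Thus $T$ and $-S$ are harmonic conjugates with respect to $u_+$ and $u_-$, which is the assertion. The remaining points follow by continuity. ∎

Let $\mathcal P$ be the class of functions holomorphic on $\mathbb C\setminus(-\infty,0]$, positive on $(0,\infty)$, and with $\operatorname{Im}f\ge0$ on the upper half-plane. We use two standard representations [15, Chapters 6 and 7], with nonnegative constants and measures:

- Each $f\in\mathcal P$ has the form $f(g)=c_0+c_1g+\int\frac g{g+\lambda}\,d\mu(\lambda)$.
- If instead $\operatorname{Im}f\le0$ on the upper half-plane, then $f(g)=c_0+\int_{[0,\infty)}\frac{d\mu(\lambda)}{g+\lambda}$.

In particular, each $f\in\mathcal P$ is concave. For $\operatorname{Im}g>0$ it satisfies $0\le\arg f(g)\le\arg g$, and $\operatorname{Im}\frac{f(g)-f(g_0)}{g-g_0}\le0$ for every $g_0>0$.

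**Lemma 6.** For $0<\delta<1$ there is $\phi_\delta\in\mathcal P$ such that $\beta^2=\phi_\delta(\alpha^2)$ and
$$\phi_\delta'(g)=1+\int_{[0,\infty)}\frac{d\mu_\delta(\lambda)}{g+\lambda},\qquad\mu_\delta\ge0,\quad\mu_\delta\ne0.$$
Consequently $S=\int_0^1\phi_\delta'(\theta\alpha^2+(1-\theta)\alpha'^2)\,d\theta>1$.

*Proof. Step 1: continuation.* Put $z=s^2$, $z_0=-\pi^2/p^2$, and
$$\ell(z)=\log\frac{\sinh\sqrt z}{\sqrt z}=\sum_{n\ge1}\log\Big(1+\frac z{\pi^2n^2}\Big).$$
For $\operatorname{Im}z>0$, the quantity $\vartheta_c=\operatorname{Im}\ell(c^2z)$ is strictly increasing in $c\ge0$. The function
$$\Gamma(z)=-\log\alpha=\log(p/\delta)+\ell(p^2z)-\ell(\delta^2z)$$
is holomorphic off $(-\infty,z_0]$. Since $\delta<p/2$, for $\operatorname{Im}z>0$ we have
$$\operatorname{Im}\Gamma=\vartheta_p-\vartheta_\delta\ge\sum_{n\text{ odd}}\arg\Big(1+\frac{p^2z}{\pi^2n^2}\Big)\ge\max\{\arg(z-z_0),\ \vartheta_p/2\}.\tag{3}$$
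So $D=\{|\operatorname{Im}\Gamma|<\pi/2\}$ lies in the half-plane $\operatorname{Re}z>z_0$. In that half-plane, $\operatorname{Re}\Gamma\to-\infty$ at $z_0$ and $\operatorname{Re}\Gamma\to+\infty$ at infinity. Hence $\Gamma$ is a proper map from $D$ to the strip $|\operatorname{Im}|<\pi/2$.

It takes real values only on $(z_0,\infty)$, where $\Gamma'>0$, so it has degree one. Therefore $g=\alpha^2=e^{-2\Gamma}$ maps $D$ conformally onto $\mathbb C\setminus(-\infty,0]$, exchanging the upper and lower halves.

For $z\in D$ with $\operatorname{Im}z>0$ we have $0<-\arg\beta=\vartheta_p-\vartheta_1<-\arg\alpha$. So $\phi(g)=\beta^2$ satisfies $0<\arg\phi(g)<\arg g$ on the upper half-plane, and $\phi\in\mathcal P$.

*Step 2: a differential equation.* Let $h(x)=x\coth x$. Logarithmic differentiation gives
$$\phi'(\alpha^2)=\frac{\beta^2}{\alpha^2}\,\frac{h(w)-h(s)}{h(w)-h(t)}=\frac{\beta^2}{\alpha^2}\,\frac{\delta\cosh w-m}{\cosh w-\delta/m}.\tag{4}$$
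Using $m=\alpha/\beta$ and $2\alpha\beta\cosh w=1-\alpha^2-\beta^2$, this becomes
$$\phi'=\frac\phi g\cdot\frac{\delta-(2+\delta)g-\delta\phi}{1-g-(1+2\delta)\phi}.$$
Put $a=1/p$ and $b=\delta/p$. The last numerator and denominator both vanish at $(g,\phi)=(b^2,a^2)$, which is the point $s=0$. Thus, by analytic continuation,
$$\phi'=X_1\,\frac{2+\delta+\delta X_2}{1+(1+2\delta)X_2},\qquad X_1=\frac\phi g,\quad X_2=\frac{\phi-a^2}{g-b^2}.\tag{5}$$

*Step 3: the sign of $\operatorname{Im}\phi'$.* On the upper half-plane, $\arg X_1$ and $\arg X_2$ lie in $(-\pi,0]$. The bounded harmonic function
$$\arg X_2-\arg X_1=\arg\frac{\phi-a^2}{\phi}-\arg\frac{g-b^2}g$$
has boundary value $\pi-\pi=0$ on $(0,b^2)$. It has nonnegative lower limits on $\mathbb R\setminus[0,b^2]$. By the maximum principle it is nonnegative.

Since $(2+\delta)/\delta>1/(1+2\delta)$, the fraction multiplying $X_1$ in (5) has argument in $[0,-\arg X_2]$. Hence $\arg X_1\le\arg\phi'\le0$, and the second representation applies to $\phi'$. Its constant term is
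$$\lim_{g\to\infty}\phi(g)/g=\sin^2(\pi a)/\sin^2(\pi b)=1.$$
Finally, $\mu_\delta\ne0$ because $\phi(0+)=0$ and $\phi(g)\not\equiv g$. ∎

**Lemma 7.** Let $0<\delta\le\gamma<1$. Put $\chi=\alpha_\delta(s)\alpha_\gamma(s)$ and $\sigma=\alpha_\delta(s)/\alpha_\gamma(s)$, and let $\chi',\sigma'$ be their values at $s'$. Define
$$F=\int_0^1\!\!\int\frac{d\mu_\gamma(\lambda)\,d\theta}{\theta(\chi+\lambda\sigma)+(1-\theta)(\chi'+\lambda\sigma')}.\tag{6}$$
With $S$ taken at the parameter $\delta$, we have $F=S-1$ if $\delta=\gamma$, and $F<S-1$ if $\delta<\gamma$.

*Proof.* The case $\delta=\gamma$ is Lemma 6, so let $\delta<\gamma$.

We first show that $\sigma$ and $\chi$ are convex functions of $g=\alpha_\delta^2\in(0,b^2]$. We have
$$1-\sigma=\frac{\sinh s\,\sinh((\gamma-\delta)s)}{\sinh(ps)\,\sinh(\gamma s)}.$$
For $z\in D$ with $\operatorname{Im}z>0$, (3) gives
$$0<-\arg(1-\sigma)=\vartheta_p-\vartheta_1+\vartheta_\gamma-\vartheta_{\gamma-\delta}\le\vartheta_p<\pi.$$
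So $1-\sigma\in\mathcal P$ as a function of $g$, and $\sigma$ is convex.

It also follows that $1/\sigma$ preserves the upper half-plane and is real analytic on $(0,b^2]$. Its Nevanlinna representation therefore has a linear coefficient $c_1\ge0$ and a measure $\nu\ge0$ carried by $\mathbb R\setminus(0,b^2]$. Since $\chi=g/\sigma$,
$$\frac{d^2\chi}{dg^2}=2c_1+\int\frac{2\lambda}{(\lambda-g)^3}\,d\nu(\lambda)\ge0.$$

Next we show that, for fixed $s$, the quantity $\alpha_\delta(\phi_\delta'(\alpha_\delta^2)-1)$ is strictly decreasing in $\delta$. For $s>0$, formula (4) and the expansion $h(x)=1+\sum_n2x^2/(x^2+\pi^2n^2)$ give
$$\alpha\,\phi'(\alpha^2)=\frac{\sinh^2s}{h(s+t)-h(t)}\cdot\frac t{\sinh t}\cdot\frac w{\sinh w}\cdot\frac{w+s}w\sum_{n\ge1}\frac{2\pi^2n^2}{(w^2+\pi^2n^2)(s^2+\pi^2n^2)}.$$
Every factor decreases with $t$; for the first factor this is the convexity of $h$. So $\alpha\phi'(\alpha^2)$ is nonincreasing in $\delta$, also at $s=0$ by continuity. Since $\alpha_\delta$ is strictly increasing in $\delta$, the claim follows.

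Now let $g_\theta=\theta\alpha_\delta(s)^2+(1-\theta)\alpha_\delta(s')^2$, and choose $s_\theta\ge0$ with $\alpha_\delta(s_\theta)^2=g_\theta$. By convexity, the inner integral in (6) is at most
$$\int\frac{d\mu_\gamma(\lambda)}{\chi(g_\theta)+\lambda\sigma(g_\theta)}=\frac{\alpha_\gamma}{\alpha_\delta}\big(\phi_\gamma'(\alpha_\gamma^2)-1\big)\Big|_{s_\theta}<\phi_\delta'(g_\theta)-1.$$
Integrate in $\theta$. ∎

## 3. Tensorization of the second-order conditions

Fix $\delta_0,\dots,\delta_k>0$, none equal to $1$, with $\delta_i\delta_j<1$ for $i\ne j$. Let $I=\bigsqcup_jI_j$ be a countable set with a function $s:I\to\mathbb R$. On the block $I_j$ we use the notation of Section 2 with $\delta=\delta_j$. Functions act as diagonal matrices, and $Q[\eta]=\langle\eta,Q\eta\rangle$.

Call a Hermitian matrix $M$ on $I$ *admissible* if its diagonal blocks vanish and
$$-x_\pm\le M\le1\tag{7}$$
on finitely supported vectors. Each off-diagonal block is then a contraction, so $M$ is bounded. By truncation, such inequalities extend to all of $\ell^2$, with the value $+\infty$ allowed for positive diagonal forms.

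Call $M$ *strict* if $(x_++M)[\eta]>0$ for every nonzero $\eta\in\ell^2$ on whose support $s$ is bounded.

Let $M,M'$ be admissible on $I,I'$. Put $J=\bigsqcup_jI_j\times I_j'$, and let $Z$ be the compression of $M\otimes M'$ to $\ell^2(J)$. Its diagonal blocks vanish.

**Proposition 8.** We have $Z\le T$. If $\xi\in\ell^2(J)$ satisfies $Z[\xi]=T[\xi]$, then $\xi$ is supported on $\{s=s'\}$. If in addition $M$ is strict and $s$ is bounded on the support of $\xi$, then $\xi=0$.

*Proof. Step 1: basic bounds.* Compress the positive matrices $(1-M)\otimes(1-M')$, $(x_\pm+M)\otimes(1-M')$ and $(1-M)\otimes(x'_\pm+M')$ to $J$. The cross terms vanish, leaving
$$-1\le Z,\qquad Z\le x_\pm,\qquad Z\le x'_\pm.\tag{8}$$

*Step 2: a second lower bound.* We construct a function $S_*>0$ such that
$$Z\ge-S_*,\qquad S_*<S\ \text{ where }\delta<1,\qquad S_*=S\ \text{ where }\delta>1.\tag{9}$$
If all $\delta_j<1$, take $S_*=1$. Otherwise exactly one parameter exceeds $1$, say $\delta_0=1/\gamma$, and $\delta_j<\gamma<1$ for $j\ge1$. Separate block $0$ from the others and write
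$$Z=\begin{pmatrix}0&C\\C^*&Z_1\end{pmatrix}.$$
Let $x$ be any of $x_\pm,x'_\pm$. For finitely supported $\eta$, taking Schur complements in (8) gives
$$\|C\eta\|^2\le(1+Z_1)[\eta],\qquad x^{-1}[C\eta]\le(x-Z_1)[\eta].\tag{10}$$
Adding these cancels $Z_1$, so $(1+1/x)[C\eta]\le(1+x)[\eta]$.

For this step only, relabel block $0$ by $(\delta,s,s')\mapsto(\gamma,-t,-t')$. This exchanges $\alpha$ and $\beta$ there and replaces $S$ by $1/S$. Call a positive function $V$ on $J$ *good* if $V[C\eta]\le V[\eta]$ for all finitely supported $\eta$. By (1), the functions $v_\pm=e^{\pm s}/\alpha$ and $v'_\pm=e^{\pm s'}/\alpha'$ are good.

Good functions are closed under positive combinations and integrals. They are also closed under parallel sums, because
$$(V_1^{-1}+V_2^{-1})^{-1}|\eta|^2=\min_{\eta_1+\eta_2=\eta}\big(V_1|\eta_1|^2+V_2|\eta_2|^2\big).$$
By the integral representation, $v_-f(v_+/v_-)$ is therefore good for every $f\in\mathcal P$. Apply this to
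$$f(u)=\frac{u^{1+\gamma}-1}{u^\gamma-1}=u+\frac{u-1}{u^\gamma-1}$$
and to $u/f(u)$. Both lie in $\mathcal P$ by the facts listed before Lemma 6, since $u^\gamma\in\mathcal P$. The resulting good functions are $1/\chi$ and $1/\sigma$. Likewise $1/\chi'$ and $1/\sigma'$ are good. Hence the function $F$ in (6) is good.

Return to the original labels. By Lemma 7, $F=1/S-1$ on block $0$, and $F<S-1$ elsewhere. Adding the first inequality of (10) to $F[C\eta]\le F[\eta]$ gives
$$S^{-1}[C\eta]\le(1+F+Z_1)[\eta].$$
This proves (9), with $S_*=S$ on block $0$ and $S_*=1+F$ elsewhere.

*Step 3: the inequality.* For $u=\mathsf B(u_1,u_2;l)$, formula (2) and the parallelogram law give
$$(u-Z)[\xi]=\tfrac12(u_1-Z)[(1-\tau)\xi]+\tfrac12(u_2-Z)[(1+\tau)\xi]+(l+Z)[\tau\xi].\tag{11}$$
With (8), this yields $Z\le u_\pm$. Applying it again with (9), and using Lemma 5,
$$Z\le T_*:=\mathsf B(u_+,u_-;S_*)\le\mathsf B(u_+,u_-;S)=T.$$

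*Step 4: equality.* Suppose $Z[\xi]=T[\xi]$. Then $(T-T_*)\xi=0$, and all three terms of (11) for $u=T_*$ vanish.

The first fact and (9) give $\tau\xi=0$ on the blocks with $\delta<1$. So $\tau\xi$ is supported in a single block, on which $Z$ vanishes. Then $(S_*+Z)[\tau\xi]=0$ forces $\tau\xi=0$. By Lemma 5, $\xi$ is supported on $\{s=s'\}$.

It also follows that $(u_+-Z)[\xi]=0$. Formula (11) for $u_+$ then gives $(x_+-Z)[\zeta]=0$, where $\zeta\in\ell^2$ has the same support as $\xi$.

Suppose $|s|\le R$ on this support and $M$ is strict. The compression $P$ of $x_++M$ to $\{|s|\le R\}$ is bounded, positive and injective, and $(P\otimes(1-M'))[\zeta]=0$. Therefore
$$0=(1\otimes(1-M'))[\zeta]=\|\zeta\|^2.\qquad∎$$

## 4. Proof of Theorem 2

We use standard facts about Gaussian operators [16]. Their marginals are Gaussian, all their moments are finite, and all their positive powers are trace class. After a translation, $G$ is centered. Put $\delta_j=p_j-1$, so that $\delta_i\delta_j<1$ for $i\ne j$, and write $\Lambda(A_0,\dots,A_k)=\operatorname{tr}G(\bigotimes A_j)$.

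**Existence and regularity.** Since $|\operatorname{tr}GX|^2\le\operatorname{tr}(G|X|)\operatorname{tr}(G|X^*|)$, it suffices to maximize over positive operators. A maximizing sequence has a subsequence converging weakly in each Schatten class. The tensor products are bounded and converge in the weak operator topology, so $\Lambda$ converges and a maximizer exists.

Scale $G$ so that the maximum is $1$, and let $(A_j)$ be any positive maximizer. Equality in Hölder's inequality gives
$$\operatorname{tr}_{\ne j}\Big[G\bigotimes_{i\ne j}A_i\Big]=A_j^{\delta_j}.\tag{12}$$
Hence $A_j$ is injective, and $A_j^{\delta_j}\le G_j$, the $j$-th marginal of $G$.

Write $A_j=\sum_a\lambda_a|e_a\rangle\langle e_a|$. The min-max principle gives $\sum_a\lambda_a^\theta<\infty$ for every $\theta>0$. For every integer $r\ge1$, Jensen's inequality gives
$$\lambda_a^{\delta_j}\langle e_a,(1+N)e_a\rangle^r\le\operatorname{tr}G_j(1+N)^r<\infty.$$
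It follows that $\sum_a\lambda_a^\theta\langle e_a,(1+N)e_a\rangle<\infty$ for every $\theta>0$. In particular, $RA_j^\theta$ is trace class for every position or momentum operator $R$.

**The matrix $M$.** Put $l_j(X)=\operatorname{tr}(A_j^{\delta_j}X)$. For $i\ne j$, define $\Lambda_{ij}$ by letting $\operatorname{tr}(X\Lambda_{ij}Y)$ be the value of $\Lambda$ with $X$ in slot $i$, $Y$ in slot $j$, and the maximizer elsewhere. Put
$$\Lambda^\circ_{ij}Y=\Lambda_{ij}Y-l_j(Y)A_i^{\delta_i}.$$
These maps are bounded on Hilbert–Schmidt operators.

Let $I_j$ be the set of pairs $(a,b)$ of eigenvector labels of $A_j$, and set
$$s_{ab}=\tfrac12\log\frac{\lambda_a}{\lambda_b},\qquad d_{ab}=\frac{\lambda_a^{\delta_j}-\lambda_b^{\delta_j}}{\lambda_a-\lambda_b}=(\lambda_a\lambda_b)^{(\delta_j-1)/2}m(s_{ab}).$$
Identify a tuple $(X_j)$ of finite matrices with the vector $\eta_{ab}=\sqrt{d_{ab}}\,(X_j)_{ab}$. Define a Hermitian matrix with zero diagonal blocks by
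$$M[\eta]=\sum_{i\ne j}\operatorname{tr}(X_i^*\Lambda^\circ_{ij}X_j).$$
We claim that $M$ is admissible and strict.

For Hermitian $X_j$, the finite-dimensional formula for the second derivative of a trace function gives
$$\|A_j+\varepsilon X_j\|_{p_j}=1+\varepsilon l_j+\tfrac{\varepsilon^2}2\big(\|\eta_j\|^2-\delta_jl_j^2\big)+O(\varepsilon^3),\qquad l_j=l_j(X_j).$$
Compare second-order terms in $\Lambda((A_j+\varepsilon X_j)_j)\le\prod_j\|A_j+\varepsilon X_j\|_{p_j}$. This gives $M[\eta]\le\|\eta\|^2$. Both sides split over the Hermitian and anti-Hermitian parts of a general tuple, so $M\le1$.

For the lower bound, let $\mathbf A=\bigotimes A_j$ and $Y=\sum_j(X_jA_j^{-1}-l_j)$, where each summand acts on its own factor. Expanding $\operatorname{tr}(GY\mathbf AY^*)$, and using $\lambda_a^{\delta_j}/\lambda_b=d_{ab}\,x_+(s_{ab})$, gives
$$(x_++M)[\eta]=\|G^{1/2}Y\mathbf A^{1/2}\|_2^2+\sum_j|l_j|^2\ge0.\tag{13}$$
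Replacing each $X_j$ by $X_j^*$ gives $x_-+M\ge0$.

For strictness, let $\eta\in\ell^2$ have $s$ bounded on its support. Since $\lambda_a\to0$, each column of each $X_j$ has finitely many nonzero entries. Also $l_j$ is continuous in $\eta$. Suppose $(x_++M)[\eta]=0$. Applying (13) to truncations and passing to the limit gives $l_j=0$ and $G^{1/2}Ye=0$ for every product basis vector $e$.

Since $G$ is injective, $Ye=0$ for all $e$. Thus each $X_jA_j^{-1}$ is a scalar, and this scalar is $l_j=0$. So $\eta=0$.

**The null vector.** Let $(A'_j)$ be a second positive maximizer, possibly the same one, with data $M',d',s'$. On two copies of $\mathcal H_{n_j}$, let
$$L_j=\sum_{r=1}^{n_j}(Q_r\otimes P_r-P_r\otimes Q_r)$$
be the generator of the rotation mixing the copies. Since $G$ is a centered Gaussian, $G\otimes G$ commutes with $\bigotimes_je^{i\theta L_j}$.

Apply this invariance to the tensor product of the two equations (12), and differentiate at $\theta=0$. The regularity above justifies this in trace norm. We obtain
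$$\sum_{j\ne i}(\Lambda_{ij}\otimes\Lambda'_{ij})[L_j,A_j\otimes A'_j]=[L_i,(A_i\otimes A'_i)^{\delta_i}].\tag{14}$$

To center this identity, define
$$\pi_jX=X-l_j(X)A_j,\qquad\pi_i^*X=X-\operatorname{tr}(A_iX)A_i^{\delta_i}.$$
By (12), $\pi_i^*\Lambda_{ij}=\Lambda^\circ_{ij}=\Lambda_{ij}^\circ\pi_j$. For a position or momentum operator $R$, put $\hat R=R-\operatorname{tr}(A_j^{p_j}R)$. Then $\pi_j(RA_j)=\hat RA_j$ and $\pi_j^*(RA_j^{\delta_j})=\hat RA_j^{\delta_j}$, and likewise with $R$ on the right.

Let $\hat L_j$ be $L_j$ with all operators centered in this way, using $A_j'$ in the second copy. Applying $\pi_i^*\otimes\pi_i'^*$ to (14) gives
$$\sum_{j\ne i}(\Lambda^\circ_{ij}\otimes\Lambda'^\circ_{ij})[\hat L_j,A_j\otimes A'_j]=[\hat L_i,(A_i\otimes A'_i)^{\delta_i}].\tag{15}$$

Define $\xi$ on $I_j\times I'_j$ to be $\sqrt{dd'}$ times the matrix entries of $[\hat L_j,A_j\otimes A'_j]$. Then $\xi\in\ell^2(J)$, because
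$$d_{ab}(\lambda_a+\lambda_b)^2\le4\max(1,\delta_j)(\lambda_a^{p_j}+\lambda_b^{p_j})$$
and $A_j^{p_j},A_j'^{p_j}$ have finite second moments.

The divided differences of $x^{\delta_j}$ at the eigenvalues of $A_j\otimes A_j'$ equal $Tdd'$. So (15), read entry by entry, says exactly that
$$Z\xi=T\xi.$$
By Proposition 8, $\xi$ is supported on $\{s=s'\}$.

For $\mu\in I_j$ and $\mu'\in I_j'$, the entry $\xi_{\mu\mu'}$ is a nonzero multiple of $\sinh(s_\mu+s'_{\mu'})(\hat L_j)_{\mu\mu'}$. Hence $(\hat L_j)_{\mu\mu'}=0$ unless $|s_\mu|=|s'_{\mu'}|$. As a matrix in $(\mu,\mu')$, $\hat L_j$ has rank at most $2n_j$. So only finitely many values of $|s|$ occur on its support. The last part of Proposition 8 now gives $\xi=0$.

**Conclusion.** Translate $A_j$ and $A'_j$ so that $\hat L_j=L_j$. Then $[L_j,A_j\otimes A_j']=0$, so $A_j\otimes A_j'$ is rotation invariant. The characteristic functions $\varphi,\psi$ of $A_j/\operatorname{tr}A_j$ and $A'_j/\operatorname{tr}A_j'$ are $C^2$ and satisfy
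$$\varphi(u\cos\theta+v\sin\theta)\,\psi(v\cos\theta-u\sin\theta)=\varphi(u)\psi(v).$$
Taking $u=0$ and $\theta=\pi/2$ gives $\varphi=\psi$. Differentiating at $\theta=0$, and then at $v=0$, gives
$$\nabla\varphi(u)=\varphi(u)\,\nabla^2\varphi(0)\,u.$$
Thus $\varphi$ is Gaussian. ∎

## 5. Proof of Theorem 1

First, the maximum in Theorem 2 is multiplicative. For centered $G$ and $\tilde G$, the kernel $G\otimes\tilde G$ is invariant under parity on all modes of $\tilde G$. This parity maps maximizers to maximizers and reverses the sign of the covariances between the two groups of modes. By uniqueness, those covariances vanish. So each Gaussian $A_j$ is a tensor product.

Now put $p_0=q'$ and $\mathbf p=(p_0,\dots,p_k)$. The hypotheses of Theorem 1 say that $1/p_i+1/p_j\ge1$ for all $0\le i<j\le k$. By duality,
$$C(\Phi;\mathbf p)=\sup\frac{|\operatorname{tr}A_0\Phi(A_1\otimes\dots\otimes A_k)|}{\prod_j\|A_j\|_{p_j}}.$$
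Let $C_G$ be the same supremum over Gaussian $A_0,\dots,A_k$. Choose exponents $\mathbf p^r$ satisfying the hypotheses of Theorem 2, with $1/p_j^r\to1/p_j$.

Let $\mathcal F_\varepsilon X=e^{-\varepsilon N}Xe^{-\varepsilon N}$. Let $\mathcal N_\varepsilon X=\gamma_\varepsilon*X$, where $\gamma_\varepsilon$ is the centered isotropic Gaussian probability density of variance $\varepsilon$. Both preserve Gaussian operators, contract every Schatten norm, and tend strongly to the identity on the trace class. Put
$$\Phi_\varepsilon=\mathcal N_\varepsilon\mathcal F_\varepsilon\Phi\mathcal F_\varepsilon\mathcal N_\varepsilon.$$
Let $\Omega=\sum_ae^{-\varepsilon|a|}|a,a\rangle$ in the number basis; this is a Gaussian vector. Set $G_0=(\mathcal F_\varepsilon\Phi\otimes\mathrm{id})(|\Omega\rangle\langle\Omega|)$ and $G=\mathcal N_\varepsilon G_0$. Then $G$ is Gaussian and
$$\operatorname{tr}A_0\Phi_\varepsilon(X)=\operatorname{tr}G(A_0\otimes X^{\mathsf T}).$$
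It is also injective: $Gv=0$ implies $G_0W_zv=0$ for all $z$, so $v=0$ by irreducibility.

Transposition preserves Schatten norms and Gaussian operators. Theorem 2 therefore shows that $C(\Phi_\varepsilon;\mathbf p^r)=C_G(\Phi_\varepsilon;\mathbf p^r)$, and this constant is multiplicative.

By Hölder's inequality and the nesting of Schatten classes,
$$\|\mathcal F_\varepsilon A\|_{p_j}\le\|e^{-\varepsilon N}\|_u\|A\|_{p_j^r},\qquad 1/u=|1/p_j-1/p_j^r|.$$
The factor $\|e^{-\varepsilon N}\|_u$ tends to $1$ as $r\to\infty$. Hence
$$\limsup_rC(\Phi_\varepsilon;\mathbf p^r)\le C_G(\Phi;\mathbf p).\tag{16}$$
On the other hand, testing on fixed trace-class operators gives
$$C(\Phi;\mathbf p)\le\liminf_{\varepsilon\to0}\liminf_rC(\Phi_\varepsilon;\mathbf p^r).\tag{17}$$
Together these prove part 1.

For part 2, apply (17) to $\Phi\otimes\tilde\Phi$, use multiplicativity for $\Phi_\varepsilon\otimes\tilde\Phi_\varepsilon$, and apply (16) to each factor. This gives "$\le$". Product inputs give "$\ge$". ∎

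## 6. Proofs of the corollaries

Normalize covariance matrices so that the vacuum has $V=I$. A one-mode Gaussian state with $\sqrt{\det V}=2E+1$ is unitarily equivalent to $\tau_E$. We use Minkowski's inequality $\sqrt{\det(V+V')}\ge\sqrt{\det V}+\sqrt{\det V'}$ for positive $2\times2$ matrices.

**Proof of Corollary 3.** Let $A,B$ be one-mode Gaussian states with parameters $E,F$. Then $A*B$ is a Gaussian probability density with maximum
$$h=2/\sqrt{\det(V_A+V_B)}\le1/(E+F+1),$$
with equality for thermal states. Its $L^r$ norm is $r^{-1/r}h^{1-1/r}$. So $K$ is the one-mode Gaussian constant, and products of thermal states show that $K^n$ cannot be improved.

Let $\Phi_\kappa$ be the Gaussian channel that measures $z=(Q_1+Q_2,P_1-P_2)$ on two modes and prepares the coherent state at $\kappa z$. For trace-class $A,B$ on $\mathcal H_n$,
$$\Phi_\kappa^{\otimes n}(A\otimes B^{\mathsf T})=f_\kappa*P_0,\qquad f_\kappa(z)=\kappa^{-2n}(A*B)(z/\kappa),$$
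where $P_0$ is the vacuum projection. Young's inequalities with constant $1$ [2] give
$$\|f_\kappa*(P_0*P_0)\|_{L^r}\le\|f_\kappa*P_0\|_r\le\kappa^{-2n/r'}\|A*B\|_{L^r}.$$
The right inequality for $n=1$, together with Theorem 1, gives $C(\Phi_\kappa^{\otimes n})\le\kappa^{-2n/r'}K^n$.

After rescaling, $P_0*P_0$ is an approximate identity. So $\kappa^{2n/r'}$ times the left side tends to $\|A*B\|_{L^r}$ as $\kappa\to\infty$. This proves the first inequality for trace-class operators, and it extends by approximation. The second inequality is its dual. ∎

**Proof of Corollary 4.** The channel acts by $V\mapsto\kappa V+(2c+1-\kappa)I$. By Minkowski's inequality, the thermal state is optimal among Gaussian states with a given spectrum. Theorem 1 gives the norm formula.

Let $H_p(\rho)=-p'\log\|\rho\|_p$ be the Rényi entropy. Fix $\eta\in(0,1]$ and take $q'=\eta p'$. The norm formula reads
$$H_q(\Phi^{\otimes n}\rho)-\eta H_p(\rho)\ge n\inf_{E\ge0}\big[H_q(\tau_{\kappa E+c})-\eta H_p(\tau_E)\big].$$
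With $x=E/(E+1)$,
$$H(\tau_E)-H_p(\tau_E)=-\frac{x\log x}{1-x}-\frac1{p-1}\log\frac{1-x^p}{1-x}.$$
This extends continuously to $x\in[0,1]$ and decreases to $0$ as $p\downarrow1$. The convergence is uniform by Dini's theorem. Define $f$ by $f(H(\tau_E))=H(\tau_{\kappa E+c})$. Letting $p,q\downarrow1$ gives, for $H(\rho)<\infty$,
$$H(\Phi^{\otimes n}\rho)-\eta H(\rho)\ge n\inf_{y\ge0}\,[f(y)-\eta y].\tag{18}$$

It remains to see that $f$ is convex with slopes in $(0,1]$. Put $\mathcal J(u,v)=\int_0^\infty\frac{d\lambda}{(u+\lambda)(v+\lambda)}$. Then
$$f'(H(\tau_E))=\frac{\mathcal J(\kappa E+c,\ \kappa E+c+1)}{\mathcal J(\kappa E,\ \kappa E+\kappa)}.$$
The arguments in the numerator dominate those in the denominator, so $0<f'\le1$. Moreover $(\partial_u+\partial_v)\log\mathcal J=-1/(uv\mathcal J)$, and $uv\mathcal J$ increases in both variables. So $f'$ is nondecreasing.

Thus $f$ is the supremum of its tangent lines, and (18) gives $H(\Phi^{\otimes n}\rho)\ge nf(H(\rho)/n)$. ∎

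## References

1. R. F. Werner, *Quantum harmonic analysis on phase space*, J. Math. Phys. 25 (1984).
2. R. Fulsche, N. Galke, *Quantum harmonic analysis on locally compact abelian groups*, arXiv:2308.02078.
3. E. H. Lieb, *Gaussian kernels have only Gaussian maximizers*, Invent. Math. 102 (1990).
4. G. De Palma, D. Trevisan, V. Giovannetti, L. Ambrosio, *Gaussian optimizers for entropic inequalities in quantum information*, J. Math. Phys. 59 (2018).
5. V. Giovannetti, A. S. Holevo, R. García-Patrón, Commun. Math. Phys. 334 (2015); V. Giovannetti, A. S. Holevo, A. Mari, Theor. Math. Phys. 182 (2015).
6. R. L. Frank, E. H. Lieb, J. Math. Phys. 58 (2017); A. S. Holevo, Russian Math. Surveys 72 (2017).
7. G. De Palma, D. Trevisan, V. Giovannetti, *The one-mode quantum-limited Gaussian attenuator and amplifier have Gaussian maximizers*, Ann. Henri Poincaré 19 (2018).
8. G. Adesso, L. Lami, V. Giovannetti, *Classical capacity of single-mode bosonic Gaussian channels*, arXiv:2610.22308.
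9. *Entanglement cost and classical capacity of multimode Gaussian states and channels*, arXiv:2611.22915.
10. *Gaussian is all you need: Rényi optimizers and optical channel simulation*, arXiv:2611.33955.
11. *Quantum sharp Young inequality*, arXiv:2612.16469.
12. S. Beigi, H. Mehrabi, *From qubit tensorization to Gaussian optimizers in bosonic systems*, arXiv:2610.28902.
13. OpenAI, manuscript on the entropy photon-number inequality (2026), as cited in [12].
14. G. Gour, S. Friedland, IEEE Trans. Inform. Theory 59 (2013); G. Gour, T. Kemp, Lett. Math. Phys. 107 (2017).
15. R. Schilling, R. Song, Z. Vondraček, *Bernstein Functions*, 2nd ed., De Gruyter, 2012.
16. A. S. Holevo, *Quantum Systems, Channels, Information*, 2nd ed., De Gruyter, 2019.
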